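\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defin}[theo]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Non-ergodic forest fire processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Drossel--Schwabl forest fire process on the edges of the $(d+1)$-regular tree. Vacant edges become occupied at rate $1$, and each occupied edge is ignited at rate $\lambda$, which empties its whole cluster. We show that this process has a phase transition. It is ergodic if $\lambda>9d$. If $\lambda=\ell d$, with $\ell>0$ small and fixed and $d$ large, it has a law that is periodic in time, although its rates are constant, and it has uncountably many linearly independent invariant distributions. To our knowledge, this is the first transitive graph on which the forest fire process is shown not to be ergodic.
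\end{abstract}

\maketitle

\part{Introduction}

\section{Introduction}

Let $G$ be a graph of bounded degree. Each of its sites is vacant or occupied by a plant (we keep the word \emph{tree} for graphs). The forest fire process of Henley \cite{h} and Drossel--Schwabl \cite{ds}, with parameter $\lambda>0$, obeys two rules:

\smallskip
$\bullet$ each site receives seeds at rate $1$, and a seed turns a vacant site into an occupied one;

$\bullet$ each site receives matches at rate $\lambda$, and a match on an occupied site empties its whole occupied cluster at once.
\smallskip

On a finite graph, this is an ergodic Markov chain. Does it remain ergodic on an infinite graph, for every $\lambda>0$? This is implicitly assumed whenever one speaks of \emph{the} steady state of the model. The process is neither monotone nor reversible, and as far as we know the question had not been decided on any infinite transitive graph. We show that the answer is negative on the line graph of a regular tree of large degree, which is a Cayley graph.

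We recall the known results in Subsections \ref{s11} and \ref{s12}, describe our method in Subsection \ref{s13} and give the plan in Subsection \ref{s14}.

\subsection{Existence and invariant distributions}\label{s11}
D\"urre constructed the process on $\zz^n$ \cite{du1} and proved its pathwise uniqueness for large $\lambda$ \cite{du2}. In \cite{du3}, he obtained it as a limit of finite systems on any graph of bounded degree, for every $\lambda>0$ and a large class of initial conditions. Invariant distributions exist for all $\lambda>0$ on $\zz$, by Brouwer--Pennanen \cite{bp}, and on $\zz^n$, by Stahl \cite{st}. Their uniqueness is known only when matches are frequent. On $\zz$, Bressaud--Fournier \cite{bf09} proved exponential ergodicity for $\lambda=1$. For small $\lambda$, the density estimates of van den Berg--J\'arai \cite{vj} and the scaling limits of \cite{bf10,bf11} leave uniqueness open.

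\subsection{Mean-field models and oscillations}\label{s12}
R\'ath--T\'oth \cite{rt} introduced a forest fire on the edges of the complete graph. Crane--R\'ath--Yeo \cite{cry} described it through the ages of the vertices and an integral operator with kernel $a\wedge b$. Crane \cite{cr} studied its steady state and built a stationary version on an infinite tree. These two papers are the closest to ours: the stationary objects of Section \ref{sinst} reduce to theirs when $\ell=0$.

Synchronization has been found in forest fire models whose growth or ignition is made more deterministic, see Drossel \cite{dr} and Chan--Krapivsky--Redner \cite{ckr}. Periodic laws are known for some specially designed particle systems, see Jahnel--K\"ulske \cite{jk}. Here we keep the usual Poisson rules.

\subsection{Main ideas}\label{s13}
We ignite the leaves of a large ball at a slightly periodic rate, and we show that the oscillation is still visible at the centre, whatever the radius.

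\smallskip
$\bullet$ When $d$ is large, the fire times of a vertex are, up to an error $O(1/d)$, an explicit function of the law of the fire times of its children. A perturbation may survive for a long time, but it rarely returns to its starting point. This resembles the weak survival of the contact process on trees, found by Pemantle \cite{pe}.

$\bullet$ The resulting recursion has a stationary fixed point. We show that it is \emph{unstable}: some frequencies are amplified at each generation.

$\bullet$ The errors add up over the generations, so the linear analysis cannot be used directly. We select the amplitude at the leaves by an intermediate value argument, of Wa\.zewski type.

$\bullet$ Finally, we cut the graphical construction along sites that stay vacant, as is done on $\zz$ in \cite{bf11}. This shows that the limit follows the autonomous dynamics, with no fire coming from infinity.

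\subsection{Plan}\label{s14}
Part 2 contains the definitions and the results. In Part 3, Sections \ref{sgc} and \ref{sgen} derive the recursion, Sections \ref{sinst} and \ref{slin} analyse it, Section \ref{sbc} chooses the boundary condition, and Sections \ref{sloc} and \ref{sconc} pass to the infinite tree.

\part{Notation and results}

\section{Definitions and notation}

\subsection{The model}
Let $d\geq2$, let $\TT$ be the $(d+1)$-regular tree, rooted at a vertex $o$, and let $\cE$ be its set of edges. The sites are the elements of $\cE$, and two sites are neighbours if they share an endpoint. This graph has degree $2d$. It is a Cayley graph of the free product of two cyclic groups of order $d+1$.

We slow time down by a factor $d$. Thus, from now on,
$$
\text{seeds fall at rate } 1/d \quad\text{and}\quad \text{matches fall at rate } \ell:=\lambda/d
$$
on each edge. We denote by $\Lambda_R$ the set of edges of the ball of radius $R$ around $o$.

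\subsection{Invariant distributions and periodic orbits}
For a finite set $\Lambda\subset\cE$, let $P^\Lambda_t$ be the semigroup of the forest fire process on $\Lambda$, all other edges being vacant. A function on $\{0,1\}^\cE$ is \emph{local} if it depends on finitely many edges. Since the process is not Feller, we define the infinite dynamics through finite systems, as in \cite{du3}.

\begin{defin}
A law $\mu$ on $\{0,1\}^\cE$ is \emph{regular} if, for all $t\geq0$ and all local $f$, $P_t^\Lambda f$ converges in $L^1(\mu)$ as $\Lambda\uparrow\cE$. We then define the law $\mu P_t$ by $\mu P_t(f)=\lim_\Lambda\mu(P^\Lambda_tf)$.

(i) An \emph{invariant distribution} is a regular law $\mu$ with $\mu P_t=\mu$ for all $t\geq0$.

(ii) A \emph{periodic orbit} is a non-constant periodic family $(\mu_s)_{s\in\rr}$ of regular laws with $\mu_sP_t=\mu_{s+t}$ for all $s\in\rr$ and $t\geq0$.
\end{defin}

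\section{Main results}

\subsection{Frequent matches}
The first statement is elementary. It rests on a comparison with independent sites, as in \cite{du2,bf09}.

\begin{prop}\label{large}
Let $d\geq2$ and $\ell>9$. There is an invariant distribution $\nu$ such that, for all local $f$, $\|P_t^\Lambda f-\nu(f)\|_\infty\to0$ as $t\to\infty$ and $\Lambda\uparrow\cE$. In particular, there is no other invariant distribution and no periodic orbit.
\end{prop}

\subsection{Rare matches}
Here is our main result.

\begin{theo}\label{main}
There is $\ell_0>0$ such that, for every $\ell\in(0,\ell_0)$ and all $d$ large enough (depending on $\ell$), the forest fire process on $\cE$ with $\lambda=\ell d$ has

(a) a periodic orbit;

(b) uncountably many linearly independent invariant distributions.

\noindent Under all these laws, the cluster of each edge has a finite expected size.
\end{theo}

The theorem does not cover the limit $\lambda\to0$ with $d$ fixed, and it says nothing about $\zz^n$. We do not claim that the laws we build are invariant under all automorphisms of $\TT$.

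\subsection{Heuristic arguments}
Suppose that the children of a vertex burn at a rate modulated by $e^{i\omega t}$. To first order, the vertex reproduces this modulation, multiplied by a gain $z(i\omega)$. For a very fast modulation, the ages of the vertices have no time to react, and the gain is a number $\kappa<1$, close to $1$ when $\ell$ is small. The delayed reaction of the ages adds a correction:
$$
|z(i\omega)|^2\simeq\kappa^2+\gamma/\omega^2 .
$$
The key point is that $\gamma$ is positive and does not vanish as $\ell\to0$. We can therefore choose $\omega$ so that this frequency is amplified while all its harmonics are damped. An oscillation that is invisible far away then becomes visible near $o$.

\part{Proofs}

Except in Section \ref{sinst}, constants $C$ may depend on $\ell$ and on the frequency $\omega$, but never on $d$, on the size of the tree or on the boundary condition. We often use the multivariate Mecke formula \cite[Chapter 4]{lp}. It states that the expectation of a sum over $n$-tuples of distinct points of a Poisson measure is obtained by adding $n$ points to the measure and integrating them against the intensity.

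\section{Graphical construction}\label{sgc}

\subsection{Seeds and islands}
On each edge $e$, consider an independent Poisson measure on $\rr\times(0,\infty)$ with intensity $d^{-1}ds\,\ell e^{-\ell x}dx$. A point $(s,x)$ is a \emph{seed}, and $[s,s+x]$ is its \emph{life}. If $e$ is vacant just before $s$, a plant appears on $e$. If this same plant is still there at time $s+x$, its cluster burns. The plants of an initial configuration receive independent exponential lives with rate $\ell$. By lack of memory, this gives the required dynamics.

On a finite subtree $T$, we also allow each leaf to carry a locally finite set of \emph{ignition times}, independent of the seeds. At such a time, the cluster touching the leaf burns. Almost surely, there are arbitrarily negative times at which no seed of $T$ is alive. Starting from the empty configuration at these times defines the process on $T$ for all $t\in\rr$.

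Two seeds are \emph{adjacent} if their edges share an endpoint (or coincide) and their lives intersect. The connected components for this relation are called \emph{islands}. Plants from different islands never interact, so that
\begin{equation}\label{star}
\text{deleting seeds outside an island does not change the fate of its seeds.}
\end{equation}

\begin{proof}[Proof of Proposition \ref{large}]
Give a seed with life length $x$ the weight $x+1/\ell$. The seeds adjacent to it lie on $2d+1\leq3d$ edges. If $x'$ is exponential with rate $\ell$, their expected total weight is at most
$$
3\,\E[(x+x')(x'+1/\ell)]\leq(9/\ell)(x+1/\ell).
$$
By the Mecke formula, the expected number of self-avoiding chains of $n$ seeds decays geometrically. Hence all islands of $\cE$ are finite, and treating them one by one defines a stationary process $(\eta_t)_{t\in\rr}$. Let $\nu$ be the law of $\eta_0$.

Fix a local $f$. The value $f(\eta_t)$ depends only on the finitely many islands containing a seed alive at time $t$ on the support of $f$. So the process on $\Lambda$ started from $\eta_0$, with the same seeds and lives, gives the same value at time $t$ when $\Lambda$ is large. Thus $\nu$ is regular and invariant.

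Now start the process on $\Lambda$ from an arbitrary configuration at time $0$. As $t\to\infty$ and $\Lambda\uparrow\cE$, with probability tending to $1$, the above islands lie in $\Lambda\times(t/2,\infty)$, and the lives of the initial plants on their edges, on the neighbouring edges and on the support of $f$ end before $t/2$. Then the two processes give the same value to $f$ at time $t$.
\end{proof}

\subsection{Busy periods}
Let $v$ be a vertex of a finite subtree $T$, and let $T_v$ be the subtree of its descendants. The lives of the seeds on the child edges of $v$ cover a union of disjoint intervals, the \emph{busy periods} of $v$. We identify a busy period $B$ with its set of seeds. We write $|B|$ for its length and $\#B$ for its number of seeds.

\begin{lem}\label{busy}
Assume that each non-leaf vertex of $T$ has at least $d/2$ children, and that $d$ is large. Let $v$ be such a vertex, let $I$ be an interval of length $b\geq0$, and let $\cB$ be the set of busy periods of $v$ that meet $I$.

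(i) We have $\E\sum_{B\in\cB}(|B|+\#B)\leq C(1+b)$.

(ii) With probability at least $1-C(1+b)^2/d$, the seeds of $\cB$ lie on distinct edges, and the island of each $B\in\cB$ contains no other busy period of $v$ and no seed outside $T_v$.
\end{lem}

\begin{proof}
\step1 The seeds on the child edges of a vertex form an $M/M/\infty$ queue with arrival rate $r\leq2$ and service rate $\ell$. Their edges are chosen uniformly, independently of their lives. The busy periods have i.i.d.\ shapes and are separated by exponential times with rate $r$. All moments of $|B|$ and $\#B$ are bounded uniformly in $r\leq2$.

We can therefore realize the busy periods as a subfamily of a Poisson process of \emph{candidates}, which start at rate $r$ and have i.i.d.\ shapes: a candidate is kept if no kept candidate is running when it starts. We do this independently at each vertex. This gives (i), as well as $\E(\sum_{\cB}\#B)^2\leq C(1+b)^2$. Hence two seeds of $\cB$ share an edge with probability at most $C(1+b)^2/d$.

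\step2 Link a candidate $B$ at a vertex $w$ to a candidate $B'$ at a child $w'$ of $w$ if they intersect in time and $B$ has a seed on $ww'$. Busy periods in the same island are joined by a chain of links. Put $W(B)=\#B\,(1+|B|)\geq1$, and let $M$ bound $4\E[W^2]$ for all $r\leq2$. Given $B$, the integral of $W(B')$ against the intensity of the candidates $B'$ linked to $B$ is at most
\begin{align*}
2\,\#B\ \E[(|B|+|B'|)W(B')]&\leq M\,W(B) &&\text{for a step down},\\
2\,\E[(|B|+|B'|)(2\#B'/d)W(B')]&\leq (M/d)\,W(B) &&\text{for a step up}.
\end{align*}
For the second line, a given child edge carries a seed of $B'$ with conditional probability at most $2\#B'/d$.

If the last assertion of (ii) fails, there is a self-avoiding chain of links, starting from a candidate at $v$ that meets $I$, which either consists of one step up, or has $j\geq1$ steps down and $j$ steps up. We apply the Mecke formula and integrate from the end of the chain. The expected number of such chains is at most
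$$
C(1+b)\Big(M/d+\sum_{j\geq1}(4M^2/d)^j\Big),
$$
which is at most $C(1+b)/d$ when $d\geq8M^2$.
\end{proof}

\section{From one generation to the next}\label{sgen}

\subsection{Signals}
Fix $\omega>0$ and put $\tau=2\pi/\omega$. A \emph{signal} is a locally finite random set $\xi\subset\rr$, unbounded from below, whose law is invariant under translation by $\tau$, and with $\Pr[t\in\xi]=0$ for each $t$. Its \emph{age} $A_t$ is the time elapsed at $t$ since its last point. We put
$$
F^\xi_t(b)=\Pr[A_t\geq b]=\Pr[\xi\cap(t-b,t]=\emptyset].
$$

Let $\xi_0$ be a signal. For $n\geq1$, consider the process on the $d$-ary tree of height $n$, whose leaves are ignited by independent copies of $\xi_0$. Let $\xi_n$ be the set of times at which a fire destroys a plant on an edge at the root. This is again a signal. Let $q_n(t)$ be the probability that all edges at the root are vacant at time $t$.

\subsection{The ideal recursion}
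Given a signal $\xi$, let seeds be born at rate $1$. A seed born at time $s$ receives the \emph{deadline}
$$
\min\big(s+x,\ \inf(\xi'\cap(s,\infty))\big),
$$
where $x$ is exponential with rate $\ell$ and $\xi'$ is a copy of $\xi$, both drawn afresh for each seed. A seed is \emph{present} from its birth until the next fire, and a fire occurs whenever a present seed reaches its deadline. As before, we start from the times at which no seed is alive. We denote by $\Phi\xi$ the signal of fire times, and by $q^\xi(t)$ the probability that no seed is present at time $t$.

Let $\phi$ be the intensity measure of $\Phi\xi$. The seeds born after a fire are independent of those born before. A seed born at time $t-b$ has its deadline after $t$ with probability $e^{-\ell b}F^\xi_t(b)$. Hence the last fire before $t$ has the law
\begin{equation}\label{last}
\exp\Big(-(t-\sigma)+\int_0^{t-\sigma}e^{-\ell b}F^\xi_t(b)\,db\Big)\,\phi(d\sigma),\qquad\sigma\leq t,
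\end{equation}
and
\begin{equation}\label{qq}
q^\xi(t)=\int_{\sigma\leq t}e^{-(t-\sigma)}\phi(d\sigma).
\end{equation}

\begin{lem}\label{onestep}
For $d$ large, any signal $\xi_0$, and all $n\geq0$, $t\in\rr$ and $b\geq0$,
$$
|F_t^{\xi_{n+1}}(b)-F_t^{\Phi\xi_n}(b)|\leq C(1+b)^2/d,\qquad |q_{n+1}(t)-q^{\xi_n}(t)|\leq C/d .
$$
\end{lem}

\begin{proof}
Let $v$ be the root of the tree of height $n+1$. For each child $w$, run the process on $T_w$ alone, and let $\xi^w$ be its signal at $w$. (If $w$ is a leaf, $\xi^w$ is its set of ignition times.) The $\xi^w$ are independent copies of $\xi_n$, independent of the seeds on the edges $vw$. Define an auxiliary system by the rules of $\Phi$, using these seeds, and using $\xi^w$ for the deadline of every seed on $vw$.

Let $I=[t-b,t]$ and let $\cB$ be as in Lemma \ref{busy}. Both the true system at $v$ and the auxiliary system are empty outside the busy periods. Condition on the seeds at $v$. If those of $\cB$ lie on distinct edges, their deadlines use independent copies of $\xi_n$, so the auxiliary system has the conditional law of the ideal one on $I$.

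It remains to check that, on the event of Lemma \ref{busy}(ii), the true and auxiliary systems agree during each $B\in\cB$. By \eqref{star}, we may delete all other busy periods of $v$. Each edge $vw$ then carries at most one seed. Until the resulting plant is destroyed, no fire crosses $vw$, so the process on $T_w$ evolves as if it were alone. This plant therefore brings a fire to $v$ exactly at its deadline, unless an earlier fire at $v$ has removed it. These are the auxiliary rules.
\end{proof}

\section{The stationary signal and its instability}\label{sinst}

The parameter $d$ plays no role here. In this section, constants $C$ and $O(\cdot)$ terms are uniform in $\ell$ small.

\subsection{The fixed point}

\begin{lem}\label{fixed}
For $\ell\in(0,1]$, there is a smooth probability density $p$ on $[0,\infty)$ such that, with $F_*(a)=\int_a^\infty p$,
$$
p'=-up,\qquad\text{where}\quad u(a)=1-e^{-\ell a}F_*(a).
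$$
We have $\alpha:=p(0)\in[1/2,1]$, $p'(0)=0$, $p(a)\leq e^{(1-a)/2}$ and $|p^{(j)}|\leq C_jp$. As $\ell\to0$, $p(a)\to\frac12\cosh^{-2}(a/2)$ and $u(a)\to\tanh(a/2)$.
\end{lem}

\begin{proof}
For $\alpha\in[0,1]$, solve $F'=-\alpha e^{-U}$ and $U'=1-e^{-\ell a}F$, with $F(0)=1$ and $U(0)=0$. Since $F\leq1$, we have $U(a)\geq a-1/\ell$. So the solution is global and $F(\infty)$ is continuous in $\alpha$. It equals $1$ for $\alpha=0$. It is nonpositive for $\alpha=1$, because $F>0$ would give $U(a)\leq a$ and hence $F(\infty)\leq0$. Choose $\alpha$ with $F(\infty)=0$ and put $p=\alpha e^{-U}$. Then
$$
\alpha=\int up=\frac12+\int(1-e^{-\ell a})F_*p\geq\frac12 .
$$
Hence $u(a)\geq\int_0^ap\geq(1-e^{-a})/2$, which gives the bound on $p$. The derivatives are bounded by induction from
\begin{equation}\label{uprime}
u'=\ell(1-u)+e^{-\ell a}p .
\end{equation}
Finally $\alpha-1/2\leq C\ell$, so the solution converges to that of the equation with $\ell=0$ and $\alpha=1/2$, which is the stated one.
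\end{proof}

Put $S=p/\alpha$, so that $S(a)=\exp(-a+\int_0^ae^{-\ell b}F_*(b)\,db)$. Let $\xi_*$ be the stationary renewal process whose gaps have tail $S$. Its age has density $p$, that is, $F_t^{\xi_*}=F_*$.

\subsection{The branching operator}
Let $H$ be the complex space $L^2(p(a)da)$, and write $\la f,f'\ra=\int ff'p$, without conjugation. Put $m(a)=(1-e^{-\ell a})/\ell$ and
$$
Kf(a)=\int_0^\infty m(a\wedge b)f(b)p(b)\,db=\int_0^ae^{-\ell b}\Big(\int_b^\infty fp\Big)db .
$$
Since $m(a\wedge b)\leq b$, we have $|Kf|+|(Kf)'|\leq C\|f\|_H$. Moreover
\begin{equation}\label{Kder}
Kf(0)=0,\qquad(Kf)'(0)=\la1,f\ra,\qquad(Kf)''=-\ell(Kf)'-e^{-\ell a}pf .
\end{equation}
The operator $K$ is self-adjoint, nonnegative and Hilbert--Schmidt, and its kernel is positive. Its largest eigenvalue $\kappa$ is therefore simple, with a positive eigenfunction $\theta$ of norm $1$. Let $\kappa_2$ be its second eigenvalue, and let $c_1=\la1,\theta\ra^2$.

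\begin{lem}\label{spec}
We have $\kappa<1$. As $\ell\to0$,
$$
\kappa\to1,\qquad\kappa_2\to1/6,\qquad c_1\to3/4,\qquad\la\theta,u\ra\to1/\sqrt3 .
$$
\end{lem}

\begin{proof}
Since $\int_b^\infty up=p(b)$, equation \eqref{uprime} gives
\begin{equation}\label{Ku}
Ku(a)=\int_0^ae^{-\ell b}p(b)\,db=u(a)-\ell\int_0^a(1-u)<u(a)\qquad(a>0).
\end{equation}
Pairing with $\theta$ gives $\kappa<1$.

By Lemma \ref{fixed} and dominated convergence, the kernel $\sqrt{p(a)}\,m(a\wedge b)\sqrt{p(b)}$ converges in $L^2$ as $\ell\to0$. It thus suffices to diagonalize the limit operator, which is that of \cite{cr,cry}. Put $x=\tanh(a/2)$, so that $p\,da=dx$ on $(0,1)$. By \eqref{Kder}, the equation $Kf=zf$ becomes $z((1-x^2)f_x)_x=-2f$ with $f(0)=0$. The Legendre polynomial of odd degree $j$ is an eigenfunction, with $z=2/(j(j+1))$, and these polynomials span $L^2(0,1)$. The two largest eigenvalues are $1$ and $1/6$, and the first eigenfunction is $\sqrt3\,x$.
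\end{proof}

\subsection{The gain}
Let $\chi_s(a)=e^{-sa}$, for $s=0$ or $s$ purely imaginary and large. We will see in Section \ref{slin} that the linearization of $\Phi$ acts on the mode $e^{st}$ by
$$
L_sf=Kf-\la1,f\ra\,y_s,\qquad\text{where}\quad y_s=\frac{K\chi_s}{\la1,\chi_s\ra}.
$$
For $s=0$, we have $L_0f=K(f-\la1,f\ra)$, so that $\|L_0\|\leq\kappa<1$.

\begin{prop}\label{gain}
There is $\ell_0>0$ such that, for each $\ell\in(0,\ell_0)$, there is a non-degenerate interval $J\subset(0,\infty)$ with the following properties. Let $\omega\in J$, $k\in\zz\setminus\{0\}$ and $s=ik\omega$.

(a) The number $D_k=(1+s)\la1,\chi_s\ra/\alpha$ satisfies $1/2\leq|D_k|\leq2$, and $\|y_s\|_H\leq1$.

(b) The operator $L_s$ has a simple eigenvalue $z(s)$, whose spectral projection $Q_s$ satisfies $\|Q_s\|\leq2$ and $\|L_s(1-Q_s)\|\leq1/2$. On the range of $Q_s$, we have $|\la1,f\ra|\geq\|f\|_H/2$.

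(c) We have $|z(i\omega)|>1$ and $\sup_{|k|\geq2}|z(ik\omega)|<1$.

(d) The function $f_0(a)=\int_0^ae^{-\ell b}p(b)(1-e^{-i\omega b})\,db$ satisfies $Q_{i\omega}f_0\neq0$.
\end{prop}

\begin{proof}
We take $\ell$ small enough that $\kappa\geq9/10$ and $\kappa_2\leq1/5$. Let $s$ be purely imaginary and large.

\step1 We estimate $y_s$. We integrate by parts repeatedly, using
$$
\int_0^\infty r\chi_s\,da=\frac{r(0)}s+\frac1s\int_0^\infty r'\chi_s\,da .
$$
Since $p'(0)=0$, this gives
\begin{equation}\label{one}
\la1,\chi_s\ra=\frac\alpha s\big(1+O(|s|^{-2})\big).
\end{equation}
Next, $\la f,y_s\ra=\int r\chi_s\,da/\la1,\chi_s\ra$ with $r=pKf$. By \eqref{Kder}, we have $r(0)=0$, $r'(0)=\alpha\la1,f\ra$ and $\int|r''|\leq C\|f\|_H$. Hence $\|y_s\|_H\leq C/|s|$.

If $f$, $f'$ and $f''$ are bounded uniformly in $\ell$, we can integrate by parts twice more. Since $r''(0)=-\alpha(\ell\la1,f\ra+\alpha f(0))$, we get
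\begin{equation}\label{fy}
\la f,y_s\ra=\frac{\la1,f\ra}s-\frac{\ell\la1,f\ra+\alpha f(0)}{s^2}+O(|s|^{-3}).
\end{equation}

Let $\vartheta$ be the solution of $(\kappa-K)\vartheta=1-\sqrt{c_1}\,\theta$ orthogonal to $\theta$, and let $c_2=\la1,\vartheta\ra$. By the spectral theorem, $\|\vartheta\|_H\leq2$ and
\begin{equation}\label{c2}
0\leq c_2\leq\frac{1-c_1}{\kappa-\kappa_2}.
\end{equation}
By \eqref{Kder} and the equations they solve, $\theta$ and $\vartheta$ are uniformly bounded together with their first two derivatives. So \eqref{fy} applies to both. Note that $\theta(0)=0$.

\step2 We expand the eigenvalue. We have $\|L_s-K\|\leq C/|s|$. Integrating the resolvent along the circle of centre $\kappa$ and radius $1/4$, we find a simple eigenvalue $z=z(s)=\kappa+O(1/|s|)$, whose projection is
\begin{equation}\label{proj}
Q_s=\la\theta,\cdot\,\ra\,\theta+O(1/|s|).
\end{equation}
With Step 1 and Lemma \ref{spec}, this proves (a) and (b) as soon as $\omega$ is large.

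Let $f_s=\theta+O(1/|s|)$ be the eigenfunction with $\la\theta,f_s\ra=1$. It solves
\begin{equation}\label{eig}
(K-z)f_s=\la1,f_s\ra\,y_s .
\end{equation}
We first pair \eqref{eig} with $\vartheta$. Since $(\kappa-z)\la\vartheta,f_s\ra=O(|s|^{-2})$, we obtain from \eqref{fy}
$$
\sqrt{c_1}-\la1,f_s\ra=\la1,f_s\ra\,\frac{c_2}s+O(|s|^{-2}),
$$
whence $\la1,f_s\ra=\sqrt{c_1}(1-c_2/s)+O(|s|^{-2})$. We then pair \eqref{eig} with $\theta$:
$$
\kappa-z=\la1,f_s\ra\la\theta,y_s\ra=\frac{c_1}s-\frac{c_1(c_2+\ell)}{s^2}+O(|s|^{-3}).
$$
As $s$ is purely imaginary, it follows that
\begin{equation}\label{mod}
|z(s)|^2=\kappa^2+\frac{\gamma}{|s|^2}+O(|s|^{-3}),\qquad\gamma:=c_1\big(c_1-2\kappa(c_2+\ell)\big).
\end{equation}
By \eqref{c2} and Lemma \ref{spec}, $\limsup_{\ell\to0}c_2\leq3/10$. Therefore
$$
\liminf_{\ell\to0}\gamma\geq\frac34\Big(\frac34-\frac35\Big)>0 .
$$

\step3 Let $J$ be the set of $\omega>0$ with $2(1-\kappa^2)\leq\gamma/\omega^2\leq3(1-\kappa^2)$. By Lemma \ref{spec}, this is a non-degenerate interval and $\min J\to\infty$ as $\ell\to0$. For $\ell$ small, \eqref{mod} gives
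$$
|z(i\omega)|^2\geq\kappa^2+\tfrac32(1-\kappa^2),\qquad|z(ik\omega)|^2\leq\kappa^2+\tfrac45(1-\kappa^2)\quad(|k|\geq2).
$$
This proves (c). Finally, \eqref{Ku} and an integration by parts give $f_0=Ku+O(1/\omega)$. By \eqref{proj}, $Q_{i\omega}f_0=\kappa\la\theta,u\ra\theta+O(1/\omega)$, and (d) follows from Lemma \ref{spec}.
\end{proof}

\section{Linearization of the recursion}\label{slin}

We now fix $\ell\in(0,\ell_0)$ and $\omega\in J$. Let $\cH$ be the space of real $\tau$-periodic functions $t\mapsto g_t\in H$, with norm $\|g\|^2=\tau^{-1}\int_0^\tau\|g_t\|_H^2\,dt$. We write $\hat g(k)=\tau^{-1}\int_0^\tau e^{-ik\omega t}g_t\,dt$, and we use the same notation for scalar functions and measures. Let $\cL$ be the bounded operator on $\cH$ that acts on $\hat g(k)$ by $L_{ik\omega}$.

The \emph{profile} of a signal $\xi$ is the element of $\cH$ given by
\begin{equation}\label{profile}
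g_t(a)=\int_0^ae^{-\ell b}\big(F_t^\xi(b)-F_*(b)\big)db=\E[m(a\wedge A_t)]-K1(a).
\end{equation}

\begin{lem}\label{lin}
Let $\xi$ be a signal with profile $g$. As $\|g\|\to0$, uniformly in $\xi$,

(i) $\delta:=\sup_{t,b}|F_t^\xi(b)-F_*(b)|$ tends to $0$;

(ii) the profile of $\Phi\xi$ is $\cL g+o(\|g\|)$;

(iii) $D_1\,\widehat{q^\xi}(1)=-\la1,\hat g(1)\ra+o(\|g\|)$.
\end{lem}

\begin{proof}
\step1 The quantity $F_t^\xi(b)\in[0,1]$ is a nonincreasing function of the interval $(t-b,t]$, while $F_*$ is $1$-Lipschitz and decreases from $1$ to $0$. So if $|F^\xi_t(b)-F_*(b)|\geq\delta_0$ at one point, then $F^\xi-F_*$ has a constant sign and modulus at least $\delta_0/4$ on a rectangle of values of $(t,b)$. The sides of this rectangle are bounded from below, and its $b$-coordinates from above, in terms of $\delta_0$ only. By \eqref{profile}, this bounds $\|g\|$ from below, which proves (i). We also note that
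$$
g_t(0)=0,\qquad|g|\leq\delta/\ell,\qquad|\partial_ag|\leq\delta .
$$

\step2 Let $\phi$ be the intensity of $\Phi\xi$ and $A^+_t$ its age. Put $\psi(d\sigma)=\phi(d\sigma)-\alpha\,d\sigma$ and $\zeta=q^\xi-\alpha$. The function $\zeta$ is bounded and periodic, and by \eqref{qq}, $\psi=\zeta+\zeta'$ in the sense of distributions. For a function $r$ on $[0,\infty)$, write $r*\psi(t)=\int_{\sigma\leq t}r(t-\sigma)\psi(d\sigma)$.

Let $f$ be either the constant $1$ or one of the functions $m(a\wedge\cdot)$. By \eqref{last},
$$
\E[f(A^+_t)]=\int_{\sigma\leq t}(fSe^{g_t})(t-\sigma)\,\phi(d\sigma).
$$
We rewrite this as
\begin{equation}\label{expand}
\E[f(A^+_t)]-\la f,1\ra=\la f,g_t\ra+(fS)*\psi(t)+R^f_t,
\end{equation}
where
$$
R^f_t=\la f,e^{g_t}-1-g_t\ra+r_t*\psi(t),\qquad r_t=fS\,(e^{g_t}-1).
$$
By Step 1, $r_t(0)=0$ and $|r_t|+|r_t'|\leq C\delta S$. An integration by parts gives $r_t*\psi(t)=\int_0^\infty(r_t+r_t')(b)\,\zeta(t-b)\,db$. Thus, uniformly in $f$,
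$$
|R_t^f|\leq C\delta\big(\|g_t\|_H+S*|\zeta|(t)\big).
$$
The $L^2$ norm of the right side over a period is at most $C\delta(\|g\|+\|\zeta\|_2)$.

\step3 Take $f=1$. The left side of \eqref{expand} vanishes. With $D_0=1/\alpha$, taking Fourier coefficients gives
\begin{equation}\label{zeta}
\widehat{S*\psi}(k)=D_k\,\hat\zeta(k)=-\la1,\hat g(k)\ra-\widehat{R^1}(k),\qquad k\in\zz .
\end{equation}
Since $|D_k|\geq1/2$, Parseval's identity gives $\|\zeta\|_2\leq2\|g\|+C\delta(\|g\|+\|\zeta\|_2)$. Hence $\|\zeta\|_2\leq3\|g\|$ for $\delta$ small, and all the remainders are $O(\delta\|g\|)$ in $L^2$. Point (iii) is \eqref{zeta} with $k=1$.

Now take $f=m(a\wedge\cdot)$. The left side of \eqref{expand} is the profile of $\Phi\xi$ at $(t,a)$, and $\la f,g_t\ra=Kg_t(a)$. With $s=ik\omega$, the $k$-th Fourier coefficient of $(fS)*\psi$ is
$$
\hat\psi(k)\,K\chi_s(a)/\alpha=\widehat{S*\psi}(k)\,y_s(a).
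$$
The functions $y_{ik\omega}$ are bounded in $H$, so (ii) follows from \eqref{zeta} and Parseval's identity.
\end{proof}

\section{Choice of the boundary condition}\label{sbc}

Let $\eta^N$ be the process on $\Lambda_N$ whose leaves are ignited by independent copies of a signal $\xi_0$. Its law $\mu^N_t$ at time $t$ is $\tau$-periodic. Fix a neighbour $v$ of $o$, and let $f_v$ be the indicator that the $d$ child edges of $v$ are vacant.

\begin{prop}\label{shoot}
Let $\delta_1>0$. There is $\e>0$ such that, for all large $d$ and then all large $N$, we can choose $\xi_0$ so that
\begin{gather}
\sup_{t,b}|F_t^{\xi_j}(b)-F_*(b)|\leq\delta_1\qquad\text{for }0\leq j\leq N-2,\label{close}\\
\Big|\frac1\tau\int_0^\tau e^{-i\omega t}\mu_t^N(f_v)\,dt\Big|\geq\frac\e{10}.\label{osc}
\end{gather}
\end{prop}

\begin{proof}
\step1 We split $\cH$ into an unstable and a stable part. Put $g_t^+=2\,\mathrm{Re}(e^{i\omega t}Q_{i\omega}\hat g(1))$ and $g^-=g-g^+$. By Proposition \ref{gain}(b)--(c) and since $\|L_0\|<1$, there is $\rho_0<1$ with $\|\cL^ng^-\|\leq C\rho_0^n\|g\|$. Fix $\rho\in(\rho_0,1)$ and set
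$$
\|g\|_+=\|Q_{i\omega}\hat g(1)\|_H,\qquad\|g\|_-=\sum_{n\geq0}\rho^{-n}\|\cL^ng^-\| .
$$
The norm $\|g\|_++\|g\|_-$ is equivalent to $\|g\|$. With $z_1=|z(i\omega)|>1$, we have
$$
\|\cL g\|_+=z_1\|g\|_+,\qquad\|\cL g\|_-\leq\rho\|g\|_- .
$$

\step2 For $0\leq\beta\leq1/(2\omega)$, take
$$
\xi_0=\{t\in\rr:\ t+\beta\sin(\omega t)\in\xi_*\},
$$
and let $g^j_\beta$ be the profile of the corresponding $\xi_j$. We have
$$
F_t^{\xi_0}(b)=F_*\big(b+\beta\sin(\omega t)-\beta\sin(\omega(t-b))\big).
$$
By Taylor's formula, $\|g^0_\beta\|\leq C\beta$, and the first Fourier coefficient of $g^0_\beta$ is $(i\beta/2)f_0+O(\beta^2)$. By Proposition \ref{gain}(d), there are constants $M\geq1$ and $M'$ such that, for all small $\e$,
$$
\|g^0_\beta\|_-\leq M\e\quad\text{for }\beta\leq M'\e,\qquad\|g^0_\beta\|_+\geq\e\quad\text{for }\beta=M'\e .
$$

For $\beta=0$, all the $\xi_j$ are stationary, so that $\|g^j_0\|_+=0$. Moreover, $\beta\mapsto g^j_\beta$ is continuous. Indeed, use the same seeds and the same copies of $\xi_*$ for all $\beta$. The event $\{\xi_j\cap(t-b,t]=\emptyset\}$ depends only on the order of finitely many times, namely those after the last instant before $t-b$ at which no seed is alive. For a given $\beta$, these times are a.s.\ distinct, so the indicator of the event is a.s.\ constant near $\beta$. Dominated convergence concludes.

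\step3 Fix $\epsilon_0>0$ with $\epsilon_0<z_1-1$ and $\epsilon_0\leq(1-\rho)/10$. By Lemma \ref{onestep}, the profiles of $\xi_{j+1}$ and $\Phi\xi_j$ differ by at most $C/d$. By Lemma \ref{lin}, we can therefore choose $\e$ small, and then $d$ large, so that the following holds. Whenever $\|g_\beta^j\|_+\leq\e$ and $\|g_\beta^j\|_-\leq M\e$, the signal $\xi_j$ satisfies \eqref{close}, and
\begin{equation}\label{cone}
\|g^{j+1}_\beta\|_+\geq z_1\|g^j_\beta\|_+-\epsilon_0\e,\qquad\|g^{j+1}_\beta\|_-\leq\rho\|g^j_\beta\|_-+\epsilon_0\e .
\end{equation}

Let $n=N-2$. By Step 2 and the intermediate value theorem, there is $\beta\in[0,M'\e]$ such that
$$
\max_{0\leq j\leq n}\|g_\beta^j\|_+=\e .
$$
We choose this $\beta$. By induction, \eqref{cone} gives $\|g^j_\beta\|_-\leq M\e$ for all $j\leq n$, which proves \eqref{close}. The maximum cannot be attained at $j<n$, because \eqref{cone} would then give $\|g_\beta^{j+1}\|_+>\e$. Hence $g=g^n_\beta$ satisfies, for $N$ large,
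$$
\|g\|_+=\e,\qquad\|g\|_-\leq(\rho^nM+1/10)\e\leq\e/5 .
$$

\step4 By Proposition \ref{gain}(b), $|\la1,\hat g(1)\ra|\geq\e/2-\e/5$. By Lemma \ref{lin}(iii) and since $|D_1|\leq2$, the first Fourier coefficient of $q^{\xi_n}$ has modulus at least $3\e/20-o(\e)$.

The subtree $T_v$ has height $n+1$. By Lemma \ref{busy}(ii) with $I=\{t\}$ and by \eqref{star}, we have $|\mu^N_t(f_v)-q_{n+1}(t)|\leq C/d$. By Lemma \ref{onestep}, $|q_{n+1}(t)-q^{\xi_n}(t)|\leq C/d$. This gives \eqref{osc}, provided that $\e$ was chosen small enough and $d$ large enough in Step 3.
\end{proof}

\section{Localization}\label{sloc}

We now show that the boundary cannot act on a fixed region in a bounded time. For a given $h>0$, call an edge \emph{$t$-open} if it is occupied in $\eta^N_t$ or receives a seed during $(t,t+h]$. The other edges stay vacant during $[t,t+h]$, and no fire crosses them.

\subsection{Open paths}

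\begin{lem}\label{paths}
There are $h>0$, $\delta_1>0$ and $\rho_1<1$ such that the following holds for $d$ large. Assume \eqref{close}. Then for every $t$ and every downward path $(v_0,\dots,v_k)$ in $\Lambda_N$ with $v_0\neq o$,
$$
\Pr[\text{all edges of the path are $t$-open}]\leq C(\rho_1/d)^k .
$$
\end{lem}

\begin{proof}
Put $e_i=v_{i-1}v_i$. Let $\Theta\geq1$, to be chosen later, and let $I=[t-\Theta,t]$. We call \emph{path seeds} the seeds on $e_1,\dots,e_k$.

\step1 For $0<i<k$, the \emph{side tree} at $v_i$ is $T_{v_i}$ without $e_{i+1}$ and $T_{v_{i+1}}$. Run the process on this side tree alone, and let $a_i$ be the age at time $t$ of its signal at $v_i$. The side processes are independent of each other and of the path seeds.

Apply Lemma \ref{busy} to $T_{v_i}$. With probability at least $1-C\Theta^2/d$, the islands of the busy periods of $v_i$ that meet $I$ contain no seed of $e_{i+1}$. By \eqref{star}, removing the branch through $e_{i+1}$ then leaves the signal at $v_i$ unchanged on $I$. Since $v_i$ has height at most $N-2$, \eqref{close} gives
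\begin{equation}\label{side}
\Pr[a_i\geq b]\leq F_*(b)+\delta_1+C\Theta^2/d\qquad(b\leq\Theta).
\end{equation}

Let $\Gamma_i$ be the union of the islands of the side tree that contain a busy period of $v_i$ meeting $I$. Let $U_i\subset\rr$ be the union of the busy periods of $v_i$ contained in $\Gamma_i$. Call $i$ \emph{bad} if the life of a seed on $e_i$ or $e_{i+1}$ meets $U_i$, and put
$$
X_i=\Pr[i\text{ is bad}\mid\text{path seeds}].
$$
The variable $X_i$ depends only on the seeds of $e_i$ and $e_{i+1}$. By Lemma \ref{busy} for the side tree, outside an event of probability $C\Theta^2/d$, the set $U_i$ consists only of the busy periods that meet $I$. These lie in an interval of mean length at most $C\Theta$. Hence $\E X_i\leq C\Theta^2/d$.

Put $\tilde a_i=a_i$ if $i$ is not bad and $a_i<\Theta$, and $\tilde a_i=\infty$ otherwise. Put also $\tilde a_0=\tilde a_k=\infty$.

\step2 We claim that the probability in the statement is at most
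\begin{equation}\label{prod}
d^{-k}\,\E\prod_{i=1}^k\big(h+m(\tilde a_{i-1}\wedge\tilde a_i)\big).
\end{equation}
We sum over the set of edges $e_j$ that are required to be occupied at time $t$. Each other edge contributes a factor at most $h/d$, independently of the past. For the occupied edges, we apply the Mecke formula to the seeds of their plants. This adds on each such $e_j$ an \emph{extra} seed, born at time $t-b_j$ and still alive at $t$, with weight $d^{-1}e^{-\ell b_j}db_j$. The extra seeds must produce plants that are all present at time $t$. The variables $\tilde a_i$ are still computed without the extra seeds.

Suppose that the extra plants are all present at time $t$, and that $i$ is not bad. A fire can enter $\Gamma_i$ from outside only through a plant on $e_i$ or $e_{i+1}$, at a time in $U_i$. Such a plant can only be an extra one, and the fire would destroy it. So up to time $t$, the plants of $\Gamma_i$ evolve as in the side process. If $a_i<\Theta$, there is thus a true fire at $v_i$ at time $t-a_i$. This forces $b_j\leq a_i$ for the extra seeds on $e_i$ and $e_{i+1}$.

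Consequently $b_j\leq\tilde a_{j-1}\wedge\tilde a_j$ for every extra seed. Integrating over the $b_j$ gives \eqref{prod}.

\step3 Fix $\rho_2\in(\kappa,1)$ and put $V=\sum_{n\geq0}\rho_2^{-n}K^n1$. Since $\sup|K^n1|\leq C\kappa^{n}$, the function $V$ is bounded and nondecreasing, and we extend it to $[0,\infty]$. It satisfies $V\geq1$ and $KV\leq\rho_2V$.

Given the path seeds, the $\tilde a_i$ are independent. By \eqref{side}, the conditional tail of $\tilde a_i$ exceeds $F_*$ by at most $\delta_1+F_*(\Theta)+C\Theta^2/d+X_i$. For each $a\in[0,\infty]$, the function $b\mapsto m(a\wedge b)V(b)$ is nondecreasing and bounded by $C$. Therefore
\begin{align*}
\E\big[(h+m(a\wedge\tilde a_i))V(\tilde a_i)\mid\text{path seeds}\big]
&\leq KV(a)+C\big(h+\delta_1+F_*(\Theta)+\Theta^2/d+X_i\big)\\
&\leq(\rho_3+CX_i)V(a),
\end{align*}
with $\rho_3<1$, if we choose $\Theta$ large, $h$ and $\delta_1$ small, and then $d$ large.

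We integrate $\tilde a_{k-1},\dots,\tilde a_1$ in this order. The expectation in \eqref{prod} is then at most $C\,\E\prod_{0<i<k}(\rho_3+CX_i)$. The variables $X_i\in[0,1]$ with indices of the same parity are independent. By the Cauchy--Schwarz inequality, this expectation is at most $C(\rho_3^2+C\Theta^2/d)^{(k-1)/2}$, which proves the lemma.
\end{proof}

\subsection{Comparison with finite systems}
From now on, $\delta_1$ is given by Lemma \ref{paths}, $d$ is large and fixed, and for each large $N$ the signal $\xi_0$ is given by Proposition \ref{shoot}.

\begin{lem}\label{local}
Let $R_0\geq1$, $t_0>0$ and $\delta>0$. There is $R$ with the following property. Let $\Lambda_R\subset\Lambda\subset\Lambda_{N-1}$ and $s\in\rr$. Start the forest fire process on $\Lambda$ at time $s$ from the restriction of $\eta^N_s$, with the same seeds and lives. With probability at least $1-\delta$, it agrees with $\eta^N$ on $\Lambda_{R_0}$ during $[s,s+t_0]$.
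\end{lem}

\begin{proof}
Let $n=\lceil t_0/h\rceil$. A vertex other than $o$ is the origin of at most $d^k$ downward paths of length $k$. By Lemma \ref{paths}, we can thus choose $R_0<R_1<\dots<R_n=R$ so that, for every $t$ and $j<n$, a $t$-open downward path from depth $R_j$ to depth $R_{j+1}$ exists with probability at most $\delta/n$.

If there is no such path, each $t$-open cluster meeting $\Lambda_{R_j}$ is surrounded by edges of $\Lambda_{R_{j+1}}$ that stay vacant during $[t,t+h]$. So if the two processes have the same plants on $\Lambda_{R_{j+1}}$ at time $t$, they have the same plants on $\Lambda_{R_j}$ during $[t,t+h]$. We apply this successively with $t=s+ih$ and $j=n-1-i$, for $i=0,\dots,n-1$.
\end{proof}

\section{Conclusion}\label{sconc}

\begin{proof}[Proof of Theorem \ref{main}]
\step1 We first prove (a). Let $f$ and $f'$ be local functions bounded by $1$, and let $t_0,\delta>0$. By Lemma \ref{local}, for all large sets $\Lambda$ and $\Lambda'$, all large $N$, all $s\in\rr$ and all $t\in[0,t_0]$,
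\begin{equation}\label{approx}
\begin{gathered}
\big|\E[f'(\eta^N_s)f(\eta^N_{s+t})]-\mu^N_s(f'P_t^\Lambda f)\big|\leq2\delta,\\
\mu_s^N\big(|P_t^\Lambda f-P_t^{\Lambda'}f|\big)\leq4\delta .
\end{gathered}
\end{equation}
Take $f'=1$. Since $P^\Lambda_tf\to f$ uniformly as $t\to0$, the functions $t\mapsto\mu^N_t(f)$ are asymptotically equicontinuous. Along a subsequence, they converge uniformly for every local $f$. The limit is a $\tau$-periodic family of laws $(\mu_t)_{t\in\rr}$.

The functions $P^\Lambda_tf$ are local, so we can let $N\to\infty$ in \eqref{approx}. This shows that each $\mu_s$ is regular and that $\mu_sP_t=\mu_{s+t}$. The bound \eqref{osc} also passes to the limit, so $t\mapsto\mu_t(f_v)$ is not constant. Thus $(\mu_t)$ is a periodic orbit. Since \eqref{approx} is uniform in $s$, the law
$$
\bar\mu_\omega=\frac1\tau\int_0^\tau\mu_s\,ds
$$
is an invariant distribution.

By Lemma \ref{paths}, the expected number of occupied downward paths starting from a given vertex is bounded uniformly in $N$ and $t$. Every edge of the cluster of an edge $e$ ends an occupied downward path starting from one of the finitely many ancestors of $e$. By Fatou's lemma, this cluster has a finite expected size under $\mu_t$ and $\bar\mu_\omega$.

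\step2 We show that $\bar\mu_\omega$ remembers the frequency $\omega$. For $t\in\rr$, put
$$
\mathcal C_\omega(t)=\lim_{\Lambda\uparrow\cE}\bar\mu_\omega\big(f_v\,P^\Lambda_{|t|}f_v\big).
$$
By \eqref{approx}, this function is continuous, and along our subsequence,
$$
\mathcal C_\omega(t)=\frac1\tau\int_0^\tau\mu_s(f_v)\mu_{s+t}(f_v)\,ds+\lim_{N}\frac1\tau\int_0^\tau\mathrm{Cov}\big(f_v(\eta^N_s),f_v(\eta^N_{s+t})\big)\,ds .
$$
Both terms are continuous and positive definite in $t$. By Bochner's theorem, they are the Fourier transforms of finite positive measures. By \eqref{osc}, the first measure has an atom at $\omega$. Hence $\mathcal C_\omega$ is the Fourier transform of a finite measure $\varsigma_\omega$ with $\varsigma_\omega(\{\omega\})>0$.

\step3 We finally prove (b). For each $\omega\in J$, the construction works for all $d$ larger than some integer $d_0(\omega)$. Since $J$ is uncountable, there is $d_1$ such that $J'=\{\omega\in J: d_0(\omega)\leq d_1\}$ is uncountable. Fix $d>d_1$.

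Suppose that countably many of the laws $\bar\mu_\omega$, $\omega\in J'$, span all the others. The measure $\varsigma_\omega$ depends linearly on $\bar\mu_\omega$, and a finite measure has at most countably many atoms. So the atoms of all the $\varsigma_\omega$ would lie in one countable set. By Step 2, this set would contain $J'$, which is impossible. Hence the family $(\bar\mu_\omega)_{\omega\in J'}$ contains uncountably many linearly independent invariant distributions.
\end{proof}

\end{document}
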